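\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ftwo}{\mathbb{F}_2}
\newcommand{\eps}{\epsilon}
\newcommand{\oo}{\{\pm1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\val}{val}

\title{Optimality of Approximate $\ftwo$-Sketching for Lipschitz Functions\\ and Lifting with a Constant-Size Gadget}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether a protocol that approximates $f(x+y)$, for a function $f\colon\ftwo^n\to[0,1]$, can do much better than a linear sketch of $f$. For $O(1/n)$-Lipschitz functions and constant accuracy the answer is no. Every one-way protocol with $c$ bits can be replaced by a sketch that samples $\mathrm{poly}(c)$ coordinates, independently of $n$. This proves a polynomial form of the conjecture of Kannan, Mossel, Sanyal and Yaroslavtsev for all such functions. For two-way protocols we show that $f$ is approximated by a non-negative combination of conjunctions of width $O(c)$.

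The method also proves that rectangles are non-negative juntas for a gadget of constant size, where earlier theorems needed $\Theta(\log n)$ bits. Two exponential lower bounds follow, both optimal up to the constant in the exponent. Linear programs that beat the ratio $7/8$ for \textsc{Max-3Sat} on $n$ variables have size $2^{\Omega(n)}$, and the convex hull of an explicit binary linear code of length $n$ has extension complexity $2^{\Omega(n)}$.
\end{abstract}

\section{Introduction}
Nearly all algorithms for data that undergoes additive updates store a linear sketch of their input, and a central question of the area is whether anything else can help. Over $\ftwo$ the question has a sharp form. Alice holds $x\in\ftwo^n$, Bob holds $y\in\ftwo^n$, and Alice sends one message from which Bob must evaluate $f^+(x,y)=f(x+y)$. Kannan, Mossel, Sanyal and Yaroslavtsev~\cite{KMSY18} conjectured that she may as well send random parities of $x$. Yaroslavtsev and Zhou~\cite{YZ19} extended the model to the approximation of real-valued functions and identified this conjecture as a major open question. They proved communication lower bounds class by class, including one for a submodular function that is $O(1/n)$-Lipschitz.

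We give a general reduction for Lipschitz functions. Here $f$ is \emph{$\alpha$-Lipschitz} if flipping one coordinate changes its value by at most $\alpha$. The sketches we produce use only parities of size one.

\begin{definition}[Approximate sketching~\cite{YZ19} and sampling]
A \emph{sketch of dimension $k$} is a random pair $(A,h)$, where $A\colon\ftwo^n\to\ftwo^k$ is linear and $h\colon\ftwo^k\to[0,1]$. It has error $\eps$ for $f\colon\ftwo^n\to[0,1]$ if $\E(h(Aw)-f(w))^2\le\eps$ for every $w$. The least dimension of such a sketch is $\bar R^{lin}_\eps(f)$. A \emph{sampling sketch} is one in which $Aw$ is a list of coordinates of $w$. The least dimension of a sampling sketch with error $\eps$ is $\bar R^{smp}_\eps(f)$.
\end{definition}

Let $\bar R^\to_\eps(f^+)$ be the least cost of a public-coin one-way protocol for $f^+$ with expected squared error at most $\eps$ on every input. Then
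\[
\bar R^\to_\eps(f^+)\le \bar R^{lin}_\eps(f)\le \bar R^{smp}_\eps(f).
\]
Two-way protocols can make adaptive queries, so we describe them by a more general object.

\begin{definition}[Conical junta]
A \emph{conjunction} $C$ is the indicator function of a subcube, and its \emph{width} $|C|$ is the number of coordinates it fixes. A \emph{conical $k$-junta} is a non-negative linear combination of conjunctions of width at most $k$.
\end{definition}

\subsection{Applications to Streaming and Property Testing}
Streaming algorithms can be converted to linear sketches when they must handle long streams. Over the integers this was shown by Li, Nguyen and Woodruff~\cite{LNW14}, and a version for streams of polynomial length by Jiang, Liu and Yu~\cite{JLY26}. Kallaugher and Price~\cite{KP20} gave separations for restricted streams. Over $\ftwo$, the conversion of Hosseini, Lovett and Yaroslavtsev~\cite{HLY19} uses $\Theta(n)$ players, and hence streams of length $\Theta(n^2)$. For two players the conjecture was confirmed in~\cite{KMSY18} for uniformly random inputs and for several special classes. In the worst case, Fourier $\ell_1$-sampling turns $c$ bits into a sketch of dimension $2^{O(c)}$.

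Our reduction uses two players. It therefore applies to any one-pass algorithm that handles $2n$ bit flips: for a Lipschitz function, such an algorithm can be replaced by one that tracks a random set of coordinates.

The relative Hamming distance to an arbitrary property $\mathcal P\subseteq\ftwo^n$ is $1/n$-Lipschitz. Blais, Brody and Matulef~\cite{BBM12} showed how to derive lower bounds for testing from communication complexity. Our result is a converse for non-adaptive distance estimation: up to a polynomial and a small change in accuracy, every query lower bound is a one-way communication lower bound for the corresponding XOR function.

\subsection{Lifting Theorems and Sketching}
A \emph{lifting theorem} extracts a query-like object for $F$ from a protocol for a composition $F\circ\G^n$, in which a two-party gadget $\G$ encodes each input bit of $F$. The conjecture above asks for such a theorem when $\G$ is XOR. Constant-size gadgets are known to suffice for certain measures, notably approximate degree~\cite{She11}. The general theorems for randomized protocols~\cite{GPW20,CFKMP21} use gadgets with $\Omega(\log n)$ bits.

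So does the theorem of G\"o\"os, Lovett, Meka, Watson and Zuckerman~\cite{GLMWZ16} that rectangles are close to conical juntas. Kothari, Meka and Raghavendra~\cite{KMR17} strengthened it and, improving on~\cite{CLRS16}, proved $2^{n^{\Omega(1)}}$ lower bounds for linear programming relaxations of constraint satisfaction problems. The size of the gadget is what keeps their bound below $2^{\Omega(n)}$. Similarly, a counting argument gives $0/1$ polytopes in $\R^n$ of extension complexity $2^{\Omega(n)}$~\cite{Rot13}, while the best explicit bound we are aware of is $2^{\Omega(n/\log n)}$~\cite{GJW18}.

\subsection{Our Results}
Table~\ref{table:results} compares our bounds with earlier ones.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\small
\begin{tabular}{|l|c|c|c|}\hline
Setting & Earlier & This paper & Result\\\hline
Lipschitz $f$, one-way, $c$ bits & $2^{O(c)}$ parities & $c^{O(1)}$ coordinates & Theorem~\ref{thm:oneway}\\\hline
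Lipschitz $f$, two-way, $c$ bits & --- & conical $O(c)$-junta & Theorem~\ref{thm:twoway}\\\hline
Gadget in the junta theorem & $\Theta(\log n)$ bits & $O(1)$ bits & Theorem~\ref{thm:gadget}\\\hline
LP size for \textsc{Max-3Sat} & $2^{n^{\Omega(1)}}$ & $2^{\Omega(n)}$ & Theorem~\ref{thm:lp}\\\hline
Explicit $0/1$ polytope in $\R^n$ & $2^{\Omega(n/\log n)}$ & $2^{\Omega(n)}$ & Theorem~\ref{thm:lp}\\\hline
\end{tabular}
\caption{Summary. The first two rows are for $O(1/n)$-Lipschitz functions and constant accuracy.}
\label{table:results}
\end{table}

\begin{itemize}
\item \textbf{One-way protocols.} For Lipschitz functions, communication, linear sketching and sampling are polynomially equivalent.

\begin{theorem}\label{thm:oneway}
Let $f\colon\ftwo^n\to[0,1]$ be $L/n$-Lipschitz, let $c,L\ge1$ and let $0<\delta<1$. If $\bar R^\to_\eps(f^+)\le c$, then
\[
\bar R^{lin}_{\eps+\delta}(f)\le\bar R^{smp}_{\eps+\delta}(f)\le (2cL/\delta)^{O(L^2/\delta^2)}.
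\]
\end{theorem}

The Lipschitz condition is used only to tolerate a small constant rate of random bit flips. Theorem~\ref{thm:noisy} applies to any one-way protocol under such noise, including protocols for promise problems.

\item \textbf{Two-way protocols.} Here the dependence on the cost is linear.

\begin{theorem}\label{thm:twoway}
Let $f,c,L,\delta$ be as above. Suppose that $f^+$ has a two-way public-coin protocol with $c$ bits and expected squared error at most $\eps$. Then each of $f$ and $1-f$ is pointwise within $\sqrt\eps+\delta$ of a conical $O_{L,\delta}(c)$-junta.
\end{theorem}

\item \textbf{A constant-size gadget.} We use Sherstov's pattern matrix gadget~\cite{She11}:
\[
\mathcal A=[81]\times\oo,\qquad \mathcal B=\oo^{81},\qquad \G((j,b),y)=b\,y_j .
\]
For $u\colon\mathcal A^n\to\R$, $v\colon\mathcal B^n\to\R$ and $w\in\oo^n$, let $\Psi_{u,v}(w)$ be the average of $u(x)v(y)$ over all pairs with $\G^n(x,y)=w$. Norms are taken with respect to the uniform probability measure.

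\begin{theorem}\label{thm:gadget}
For all non-negative $u,v$ there are weights $\lambda_C\ge0$ such that
\[
\Psi_{u,v}=\sum_C\lambda_C\,C\qquad\text{and}\qquad \sum_C 2^{|C|}\lambda_C\le\|u\|_2\|v\|_2 .
\]
\end{theorem}

This gives lifting theorems for nondeterministic communication, acceptance probabilities and non-negative rank (Corollary~\ref{cor:lift}).

\item \textbf{Linear programs.} The definitions are recalled in Section~\ref{sec:lp}.

\begin{theorem}\label{thm:lp}
(a) Fix $0<\eps<1/16$. Suppose that an LP relaxation of \textsc{Max-3Sat} on $N$ variables has value at most $1-\eps$ on every instance of optimum at most $7/8+\eps$. Then it has size $2^{\Omega(N)}$. The same holds for \textsc{Max-3Xor} with $1/2$ in place of $7/8$.

(b) There is an explicit family of binary linear codes of length $N$ whose convex hulls in $\R^N$ have extension complexity $2^{\Omega(N)}$.
\end{theorem}
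\end{itemize}

These results have two limitations. The conjecture of~\cite{KMSY18} asks for a near-linear bound for all Boolean functions, whereas Theorem~\ref{thm:oneway} concerns Lipschitz functions and its exponent depends on $L/\delta$. For two-way protocols we obtain conical juntas, and we do not obtain decision trees.

\subsection{Overview and Techniques}
All of our reductions remove one coordinate at a time. The coordinate is replaced by a random branch, and only a branch of small weight looks at the corresponding bit of the input. A potential function pays for this weight. There is no union bound over coordinates, so no factor of $\log n$ appears.

\subsubsection{One-Way Protocols}
Condition on Alice's message, and suppose that her first bit has bias $r$ given her other bits. We sample this coordinate with probability proportional to $\E r^2$ and rescale Bob's estimate to compensate. The noise absorbs the added variance. This step resembles the comparison between noise and erasures in~\cite{Sam16}.

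The step fails on the rare inputs where $|r|$ is far above average. We therefore first split Alice's distribution into parts in which Bob can hardly detect any rare event. The splitting plays the role of the density-restoring partitions of~\cite{GLMWZ16,GPW20}. We choose the potential so that it is free and can be repeated after every coordinate.

\subsubsection{Rectangles}
Removing one coordinate from a rectangle leaves an expression $u_0\otimes v_0+w_1\,u_1\otimes v_1$ with $|u_1|\le u_0$ and $|v_1|\le v_0$. We write it as
\[
\bigl(u_0\otimes v_0-|u_1|\otimes|v_1|\bigr)+\bigl(|u_1|\otimes|v_1|+w_1\,u_1\otimes v_1\bigr).
\]
For each value of $w_1$, the second part is a sum of non-negative products. The first part does not depend on $w_1$. The main observation is that it too is an average of non-negative products, obtained by perturbing $u_0$ and $v_0$ in opposite directions. The perturbations have mean zero, so their effect on the norms is of second order, and removing the coordinate pays for it.

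\section{Basics of Noisy XOR Games}
We identify $\ftwo^n$ with $\oo^n$, so that addition becomes the coordinatewise product. For $0<\rho<1$, the string $N_\rho x$ is obtained by flipping each coordinate of $x$ independently with probability $(1-\rho)/2$. We write $T_\rho g(x)=\E g(N_\rho x)$, and $\nu T_\rho$ for the law of $N_\rho x$ when $x\sim\nu$. Protocols have outputs in $[0,1]$, and all their coins are public. The output of a two-way protocol is determined by its transcript and coins.

\begin{definition}[Noisy XOR game]
In the \emph{$\rho$-noisy game on $w\in\oo^n$}, Alice receives a uniformly random $x$ and Bob receives $y=w\cdot N_\rho x$.
\end{definition}

If $f$ is $L/n$-Lipschitz, then in this game
\begin{equation}\label{eq:lip}
\E|f(xy)-f(w)|\le L(1-\rho)/2 .
\end{equation}

Entropy is measured in nats. The \emph{deficiency} of a distribution $\nu$ on $\oo^n$ is $D(\nu)=n\ln2-H(\nu)$. A bit of mean $t$ has deficiency
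\[
\psi(t)=\tfrac12\bigl((1+t)\ln(1+t)+(1-t)\ln(1-t)\bigr),\qquad \psi''(t)=\frac1{1-t^2}.
\]
Thus $\psi(t)\ge t^2/2$. For $0<\sigma<1$, the function $\sigma^2\psi(t)-\psi(\sigma t)$ is convex and non-negative.

We use one case of the reverse hypercontractive inequality.

\begin{fact}[\cite{MOS13}]\label{fact:mos}
Let $\pi=\pi_1\times\dots\times\pi_n$ be a product distribution on $\oo^n$, let $0<\kappa<1$, and let $M=\bigotimes_i(\kappa\E_{\pi_i}+(1-\kappa)\mathrm{Id})$. Every positive function $B$ satisfies $\E_\pi\ln MB\ge\frac1\kappa\ln\E_\pi B^\kappa$.
\end{fact}

\section{Sketches from One-Way Protocols}
Throughout this section $0<\rho,\eta<1$, and
\[
\sigma=\sqrt\rho,\qquad \gamma=(1-\sigma)^2/2,\qquad \Lambda(\nu)=D(\nu)-D(\nu T_\sigma)/\sigma .
\]
For $x\sim\nu$ we apply the noise in two halves: $\tilde x=N_\sigma x$ and $z=N_\sigma\tilde x$. Given $x$, the string $z$ is distributed as $N_\rho x$.

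\begin{theorem}\label{thm:noisy}
Let $\Pi$ be a one-way protocol with $c$ bits. There is a sampling sketch $h(w_S)$ with $\E|S|\le c/(\gamma\eta)$ such that, for every $w$ and every $\tau\in[0,1]$,
\[
\E(h(w_S)-\tau)^2\le\E(\Pi(x,y)-\tau)^2+c\,\eta^\gamma/\gamma ,
\]
where $(x,y)$ are the inputs of the $\rho$-noisy game on $w$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:oneway}]
Take $\rho=1-\delta/(3L)$, so that $\gamma\ge\delta^2/(72L^2)$. By~\eqref{eq:lip}, in the noisy game the protocol estimates $f(w)$ with expected squared error at most $\eps+\delta/3$. Apply Theorem~\ref{thm:noisy} with $\tau=f(w)$ and $\eta=(\delta\gamma/(3c))^{1/\gamma}$, which adds $\delta/3$ to the error. If $|S|$ exceeds $3c/(\gamma\eta\delta)=(3c/(\gamma\delta))^{1+1/\gamma}$, sample nothing and output $0$. By Markov's inequality this adds at most $\delta/3$ more.
\end{proof}

The rest of the section proves Theorem~\ref{thm:noisy}.

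\subsection{Stable Distributions}
\begin{definition}
A distribution $\nu$ is \emph{stable} if $\sum_j\theta_j\Lambda(\nu_j)\ge\Lambda(\nu)$ whenever $\nu=\sum_j\theta_j\nu_j$ is a finite mixture of distributions.
\end{definition}

\begin{lemma}\label{lem:split}
Every $\nu$ is a finite mixture $\sum_j\theta_j\nu_j$ of stable distributions with $\sum_j\theta_j\Lambda(\nu_j)\le\Lambda(\nu)$.
\end{lemma}
\begin{proof}
The function $\Lambda$ is continuous on a compact simplex. By Carath\'eodory's theorem, some finite mixture minimizes $\sum_j\theta_j\Lambda(\nu_j)$. A part of positive weight that is not stable could be split further, contradicting minimality.
\end{proof}

The next lemma says that, under a stable distribution, noise hides rare events. Its first step is the convex envelope description of strong data processing from~\cite{AGKN13}. Its second step uses reverse hypercontractivity in the manner of Liu, van Handel and Verd\'u~\cite{LHV20}.

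\begin{lemma}\label{lem:rare}
Let $\nu$ be stable and let $\Delta$ be a function of $x$ with $\Pr[\Delta\ne0]\le\eta$. Then
\[
\E\bigl[\E[\Delta\mid z]^2\bigr]\le\eta^\gamma\,\E\Delta^2 .
\]
\end{lemma}
\begin{proof}
Let $\mu$ be a distribution supported within the support of $\nu$. For small $\theta>0$ write $\nu=\theta\mu+(1-\theta)\nu_\theta$. Every mixture satisfies $\sum_j\theta_jD(\nu_j)-D(\nu)=\sum_j\theta_j\KL(\nu_j\|\nu)$, and $\KL(\nu_\theta\|\nu)=O(\theta^2)$. Applying stability and letting $\theta\to0$ gives
\begin{equation}\label{eq:sdpi}
\KL(\mu T_\sigma\|\nu T_\sigma)\le\sigma\KL(\mu\|\nu).
\end{equation}

Put $\kappa=(1-\sigma)/2$ and let $B$ be a positive function. Fix $x$, and let $\pi_i$ be the law of $z_i$ given $x$. All transition probabilities from $\tilde x_i$ to $z_i$ are at least $\kappa$. This kernel therefore equals $\kappa\E_{\pi_i}+(1-\kappa)P_i$ for a Markov kernel $P_i$, and $P_i$ carries the law of $\tilde x_i$ given $x$ to $\pi_i$. Hence $T_\sigma B=(\bigotimes_iP_i)MB$, with $M$ as in Fact~\ref{fact:mos}. By Jensen's inequality and that fact,
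\[
\E[\ln T_\sigma B(\tilde x)\mid x]\ge\E_\pi\ln MB\ge\tfrac1\kappa\ln T_\rho(B^\kappa)(x).
\]
Average over $x\sim\mu$. The Gibbs variational inequality and~\eqref{eq:sdpi} give
\[
\tfrac1\kappa\E_\mu\ln T_\rho(B^\kappa)\le\E_{\mu T_\sigma}\ln T_\sigma B\le\sigma\KL(\mu\|\nu)+\ln\E_{\nu T_\rho}B .
\]
Choose $\mu$ proportional to $\nu\cdot(T_\rho(B^\kappa))^{1/(\kappa\sigma)}$. With $g=B^\kappa$, the inequality becomes
\[
\|T_\rho g\|_{L^{1/(\kappa\sigma)}(\nu)}\le\|g\|_{L^{1/\kappa}(\nu T_\rho)} .
\]
It extends to all $g$ by continuity and because $|T_\rho g|\le T_\rho|g|$.

The operator $T_\rho$ is also a contraction from $L^1(\nu T_\rho)$ to $L^1(\nu)$. Riesz--Thorin interpolation with parameter $\vartheta=1/(2(1-\kappa))\in[1/2,1]$ shows that it is a contraction from $L^2(\nu T_\rho)$ to $L^Q(\nu)$, where
\[
1/Q=1/2-\vartheta\kappa(1-\sigma)\le1/2-\gamma/2 .
\]
By H\"older's inequality, $\E[\Delta(x)g(z)]=\E_\nu[\Delta\,T_\rho g]\le\eta^{\gamma/2}\|\Delta\|_{L^2(\nu)}\|g\|_{L^2(\nu T_\rho)}$. Take $g=\E[\Delta\mid z]$.
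\end{proof}

\subsection{Removing One Coordinate}
A prime denotes the restriction to coordinates $2,\dots,n$. Thus $x=(x_1,x')$, and $\nu'$ is the law of $x'$. Put
\[
r=\E[x_1\mid x'],\qquad q=\E r^2 .
\]
We replace $x_1$ by a variable that is usually zero.

\begin{lemma}\label{lem:step}
There is a finitely valued real random variable $a$, generated from $x'$ and fresh randomness, with the following properties.
\begin{enumerate}
\item $\Pr[a\ne0]\le q/((1-\sigma)\eta)$ and $\E[a^2\mid x']\le1/\rho$.
\item The function $\Delta=r-\E[a\mid x']$ satisfies $|\Delta|\le|r|$ and $\Pr[\Delta\ne0]\le\eta$.
\item If $\nu'_a$ is the law of $x'$ given $a$, then $\E_a\Lambda(\nu'_a)\le\Lambda(\nu)-(1-\sigma)q/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a function $t$ of $x'$ with values in $[-1,1]$, define the Jensen gap
\[
\cJ(t)=\E\psi(t)-\E\psi(\E[t\mid\tilde x']).
\]
Let $\bar r=\E[r\mid\tilde x']$. The chain rule gives $D(\nu)=D(\nu')+\E\psi(r)$ and $D(\nu T_\sigma)=D(\nu'T_\sigma)+\E\psi(\sigma\bar r)$. Since $\psi(\sigma\bar r)\le\sigma^2\psi(\bar r)$,
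\begin{equation}\label{eq:gain}
\Lambda(\nu)-\Lambda(\nu')\ge\E\psi(r)-\sigma\E\psi(\bar r)\ge\sigma\cJ(r)+(1-\sigma)q/2 .
\end{equation}

If $q=0$, take $a=0$. Otherwise let $p=\min\{1,\,q/((1-\sigma)\eta)\}$. If $p=1$, put $\hat r=r$. If $p<1$, let $\hat r$ be $r$ clipped to the interval $[-\sqrt{q/\eta},\sqrt{q/\eta}]$. Put $t=\sigma\hat r/\sqrt p$. Then $|t|\le1$, and $t^2\le1-\sigma$ when $p<1$. Draw a sign $\zeta$ with $\E[\zeta\mid x']=t$. Using an independent coin, set
\[
a=\begin{cases}\zeta/(\sigma\sqrt p)&\text{with probability }p,\\ 0&\text{otherwise.}\end{cases}
\]
Then $\E[a\mid x']=\hat r$ and $\E[a^2\mid x']=1/\rho$. This gives the first property, and Markov's inequality gives the second.

For the third property,
\[
\E_a\Lambda(\nu'_a)-\Lambda(\nu')=I(a;x')-I(a;\tilde x')/\sigma\le I(a;x')-I(a;\tilde x')=p\,\cJ(t).
\]
By~\eqref{eq:gain} it suffices to show $p\,\cJ(t)\le\sigma\cJ(r)$. If $p=1$, then $\cJ(\sigma r)\le\sigma^2\cJ(r)$ by convexity of $\sigma^2\psi(\cdot)-\psi(\sigma\,\cdot)$. If $p<1$, then $\psi''\le1/\sigma$ on an interval containing the range of $t$, so
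\[
p\,\cJ(t)\le\frac p{2\sigma}\E\Var(t\mid\tilde x')=\frac\sigma2\E\Var(\hat r\mid\tilde x')\le\frac\sigma2\E\Var(r\mid\tilde x')\le\sigma\cJ(r).
\]
The last two steps use that clipping is $1$-Lipschitz and that $\psi''\ge1$.
\end{proof}

\subsection{Constructing the Sketch}
\begin{proposition}\label{prop:sketch}
For every distribution $\nu$ on $\oo^n$ there is a random variable $\omega$, determining a set $S\subseteq[n]$ with $\E|S|\le\Lambda(\nu)/(\gamma\eta)$, such that the following holds. For every $g\colon\oo^n\to[0,1]$ there are functions $h_\omega\colon\oo^S\to[0,1]$ satisfying
\[
\E(h_\omega(w_S)-\tau)^2\le\E(g(wz)-\tau)^2+\Lambda(\nu)\,\eta^\gamma/\gamma
\]
for all $w\in\oo^n$ and $\tau\in[0,1]$.
\end{proposition}
\begin{proof}
We use induction on $n$. For $n=0$ we have $\Lambda=0$ and take $h=g$. For $n\ge1$, Lemma~\ref{lem:split} lets us first draw a stable part of $\nu$ and record it in $\omega$. Both bounds average over the parts, so we may assume that $\nu$ is stable.

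Draw $a$ from its marginal law in Lemma~\ref{lem:step}, and put $1$ in $S$ if $a\ne0$. Draw the rest of $\omega$ and $S$ by the inductive hypothesis for $\nu'_a$. None of these choices depends on $g$ or $w$. The average potential drops by at least $d=(1-\sigma)q/2$, and $\Pr[a\ne0]\le d/(\gamma\eta)$. This proves the bound on $\E|S|$.

Write $g(y)=g_0(y')+y_1g_1(y')$. Let $g^*$ be the function $g_0+\rho aw_1g_1$ clipped to $[0,1]$. The decoder knows $g^*$, because it has sampled $w_1$ whenever $a\ne0$. It applies the inductive decoder for $g^*$ to the remaining sampled coordinates.

To bound the error, evaluate $g_0$, $g_1$ and $g^*$ at $w'z'$, where $(a,x',z')$ has the joint law from Lemma~\ref{lem:step}. We have $\E[z_1\mid x',z']=\rho r$, and clipping does not increase the distance to $\tau$. Hence
\begin{align*}
\E(g(wz)-\tau)^2&=\E\bigl[(g_0-\tau)^2+2\rho w_1r(g_0-\tau)g_1+g_1^2\bigr],\\
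\E(g^*-\tau)^2&\le\E\bigl[(g_0-\tau)^2+2\rho w_1(r-\Delta)(g_0-\tau)g_1+\rho g_1^2\bigr].
\end{align*}
As $|g_0-\tau|\le1$, the second quantity exceeds the first by at most
\[
\E\bigl[2\,|\E[\Delta\mid z']|\,|g_1|-(1-\rho)g_1^2\bigr]\le\frac{\E\bigl[\E[\Delta\mid z']^2\bigr]}{1-\rho}\le\frac{\eta^\gamma q}{1-\sigma}=\frac{\eta^\gamma d}{\gamma}.
\]
Here we used Jensen's inequality to pass from $z'$ to $z$, then Lemma~\ref{lem:rare} and $1-\rho\ge1-\sigma$. Adding the inductive error completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noisy}]
Draw the coins and Alice's message. Their joint law does not depend on $w$. Let $\nu$ be the conditional law of $x$, and let $g$ be the function that Bob then applies to his input $wz$. We have $\E\Lambda(\nu)\le\E D(\nu)\le c\ln2$. Apply Proposition~\ref{prop:sketch} to $\nu$ and $g$, and average.
\end{proof}

\section{Conical Juntas from Rectangles}
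We start with the gadget, where the argument is shortest, and return to Lipschitz functions in Section~\ref{sec:twoway}.

\subsection{A Gadget of Constant Size}
\begin{proof}[Proof of Theorem~\ref{thm:gadget}]
Write $\|\cdot\|$ for $\|\cdot\|_2$. We use induction on $n$. For $n=0$, put weight $uv$ on the empty conjunction.

For $n\ge1$, separate the first coordinate of each input. Define functions of the remaining coordinates by
\[
u((j,b),\cdot)=u_{0j}+b\,u_{1j},\qquad v_0=\E_y\,v(y,\cdot),\qquad v_{1j}=\E_y\,y_jv(y,\cdot).
\]
Non-negativity gives $|u_{1j}|\le u_{0j}$ and $|v_{1j}|\le v_0$. With $j$ uniform in $[81]$, orthogonality and Bessel's inequality give
\begin{equation}\label{eq:bessel}
\E_j\bigl[\|u_{0j}\|^2+\|u_{1j}\|^2\bigr]=\|u\|^2,\qquad \E_j\bigl[\|v_0\|^2+81\|v_{1j}\|^2\bigr]\le\|v\|^2 .
\end{equation}
The uniform distribution on $\G^{-1}(w_1)$ has density $1+w_1by_j$. Therefore
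\[
\Psi_{u,v}(w)=\E_j\bigl[\Psi_{u_{0j},v_0}(w')+w_1\Psi_{u_{1j},v_{1j}}(w')\bigr].
\]

Fix $j$ and drop it from the notation. Let $(X,Y)$ equal $(-1,9)$ with probability $1/10$ and $(1/9,-1)$ with probability $9/10$. Then
\[
X,Y\ge-1,\qquad \E X=\E Y=0,\qquad \E XY=-1,\qquad \E X^2=1/9,\qquad \E Y^2=9 .
\]
Write $u_1=u_1^+-u_1^-$ and $v_1=v_1^+-v_1^-$ for the positive and negative parts. We have the identity
\begin{equation}\label{eq:identity}
u_0\otimes v_0+w_1\,u_1\otimes v_1=\E\bigl[(u_0+X|u_1|)\otimes(v_0+Y|v_1|)\bigr]+2\sum_{s,t\in\{\pm\}}\one[w_1=st]\;u_1^s\otimes v_1^t .
\end{equation}
Indeed, the first term on the right is $u_0\otimes v_0-|u_1|\otimes|v_1|$, and the second is $|u_1|\otimes|v_1|+w_1u_1\otimes v_1$.

Every function on the right of~\eqref{eq:identity} is non-negative. Since $\Psi$ is bilinear, we may apply the inductive hypothesis to each product. The factor $\one[w_1=st]$ increases widths by one. The contribution of $j$ to $\sum_C2^{|C|}\lambda_C$, before averaging over $j$, is therefore at most
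\begin{align*}
&\E\Bigl[\bigl\|u_0+X|u_1|\bigr\|\,\bigl\|v_0+Y|v_1|\bigr\|\Bigr]+4\bigl(\|u_1^+\|+\|u_1^-\|\bigr)\bigl(\|v_1^+\|+\|v_1^-\|\bigr)\\
&\qquad\le\sqrt{\|u_0\|^2+\tfrac19\|u_1\|^2}\,\sqrt{\|v_0\|^2+9\|v_1\|^2}+8\|u_1\|\|v_1\|\\
&\qquad\le\sqrt{\|u_0\|^2+\|u_1\|^2}\,\sqrt{\|v_0\|^2+81\|v_1\|^2}.
\end{align*}
Both steps are Cauchy--Schwarz, the second with $8=\sqrt{8/9}\cdot\sqrt{72}$. Average over $j$, apply Cauchy--Schwarz once more, and use~\eqref{eq:bessel}.
\end{proof}

\begin{corollary}\label{cor:lift}
Let $c$ and $k$ be non-negative integers.
\begin{enumerate}
\item Let $F$ be a partial Boolean function. Suppose that the $1$-inputs of $F\circ\G^n$ are covered by $2^c$ rectangles containing no $0$-input. Then every $1$-input of $F$ has a certificate of size at most $c$.
\item The probability that a $c$-bit randomized protocol accepts a uniformly random preimage of $w$ under $\G^n$ is, as a function of $w$, pointwise within $2^{c-k}$ of a conical $k$-junta.
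\item Let $F\colon\oo^n\to[0,1]$ have degree at most $k$ as a real polynomial. If the matrix $F\circ\G^n$ has non-negative rank at most $\xi2^k$, then $F+\xi$ is a conical $k$-junta.
\end{enumerate}
\end{corollary}
\begin{proof}
Suppose that a matrix is a sum of $R$ non-negative products $u\otimes v$, each with entries at most $1$. Then $\|u\|_2\|v\|_2\le1$ for each of them. By Theorem~\ref{thm:gadget}, the average of the matrix over the preimages of $w$ is $h(w)+e(w)$, where $h$ is a conical $k$-junta and $e$ is a non-negative combination of conjunctions of total weight at most $R2^{-k-1}$.

For the first claim, apply this to the sum of the rectangles, with $k=c$. Then $h\ge1/2$ on $1$-inputs and $h=0$ on $0$-inputs, so the conjunctions in $h$ provide the certificates. For the second claim, apply it to the accepting rectangles and average over the coins.

For the third claim, $F=h+e$. Each conjunction has spectral norm $1$, so $\|\hat e\|_1\le\xi$. Moreover $e=F-h$ has degree at most $k$. With $\chi_S(w)=\prod_{i\in S}w_i$,
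\[
e+\|\hat e\|_1=\sum_{|S|\le k}\bigl(|\hat e(S)|+\hat e(S)\chi_S\bigr).
\]
Each summand is a non-negative function of at most $k$ coordinates. Hence $e+\xi$, and with it $F+\xi$, is a conical $k$-junta.
\end{proof}

\subsection{Lower Bounds for Linear Programs}\label{sec:lp}
The \emph{extension complexity} of a polytope is the least number of inequalities describing a polyhedron that projects onto it. Following~\cite{CLRS16}, an \emph{LP relaxation of size $R$} for a constraint satisfaction problem on $N$ variables consists of a polyhedron described by $R$ inequalities, a point of it for every assignment $y$, and a linear function for every instance $I$. At the point of $y$ this function must equal $\val_I(y)$, the fraction of constraints satisfied. Its maximum over the polyhedron is the \emph{value} of the relaxation on $I$.

We use two standard results, and combine them as in~\cite{CLRS16,KMR17,GJW18}.

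\begin{fact}[\cite{Yan91,CLRS16}]\label{fact:yan}
Let $P$ be a polyhedron described by $R$ inequalities and any number of equations. Let $\ell_i$ be affine functions that are non-negative on $P$, and let $p_j\in P$. Then the matrix $(\ell_i(p_j))_{i,j}$ has non-negative rank at most $R+1$.
\end{fact}

Call an instance $I$ \emph{$k$-hard} if there is no $\theta<1$ for which $\theta-\val_I$ is a conical $k$-junta. This says that its Sherali--Adams relaxation of degree $k$ has value $1$. The \emph{Tseitin instance} of a $3$-regular graph has a variable for each edge. At each vertex it prescribes the parity of the three incident edges, and the prescribed parities have odd sum. It is unsatisfiable.

\begin{fact}[\cite{Gri01,Sch08}]\label{fact:hard}
For every $\eps>0$ and all large $n$ there are $\Omega(n)$-hard instances on $n$ variables of \textsc{Max-3Sat} with optimum at most $7/8+\eps$, and of \textsc{Max-3Xor} with optimum at most $1/2+\eps$. The Tseitin instances of a family of $3$-regular expanders with $n$ edges are $\Omega(n)$-hard.
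\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Let $I$ be a $k$-hard instance from Fact~\ref{fact:hard}, with $k=\Omega(n)$ and $k\ge3$. For $x=((j_i,b_i))_{i\le n}\in\mathcal A^n$, obtain $I_x$ by substituting the literal $b_iy_{i,j_i}$ for the $i$-th variable. This is an instance on $81n$ variables. It has the same optimum as $I$, and $\val_{I_x}(y)=\val_I(\G^n(x,y))$.

(a) Take $n=\lfloor N/81\rfloor$, leaving the other variables unused. The function $F=1-\eps-\val_I$ has degree at most $3$ and values in $[0,1]$. A relaxation of size $R$ as in the statement has value at most $1-\eps$ on every $I_x$. By Fact~\ref{fact:yan}, the matrix $F\circ\G^n$ has non-negative rank at most $R+1$. Since $F+\eps/2$ is not a conical $k$-junta, Corollary~\ref{cor:lift} gives $R+1>\eps2^{k-1}$.

(b) Let $I$ be the Tseitin instance of an explicit $3$-regular expander with $m$ vertices and $n=3m/2$ edges. Encode $y\in\ftwo^{81n}$ by listing the parities
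\[
y_{e_1,j_1}+y_{e_2,j_2}+y_{e_3,j_3}
\]
for every vertex, with incident edges $e_1,e_2,e_3$, and all $j_1,j_2,j_3\in[81]$. The image is a linear code of length $N=81^3m$. Each $\val_{I_x}$ is a real affine function of the codeword, and $\val_{I_x}\le1-1/m$ holds on the convex hull of the code. Put $F=1-1/m-\val_I$. If the convex hull has extension complexity $R$, then $F\circ\G^n$ has non-negative rank at most $R+1$. Corollary~\ref{cor:lift} with $\xi=1/(2m)$ gives $R+1>2^k/(2m)$.
\end{proof}

\subsection{Two-Way Communication of Lipschitz Functions}\label{sec:twoway}
For $u,v\colon\oo^n\to\R$, let $\Phi_{u,v}(w)=\E\,u(x)v(y)$ in the $\rho$-noisy game on $w$. The argument for the gadget loses a constant factor in the second-order terms, which we cannot afford when $\rho$ is close to $1$. We avoid the loss by enlarging the branch that reads $w_1$ and by using an exponent below $2$, which discounts rare events.

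\begin{theorem}\label{thm:noisyrect}
Let $0<\rho<1$ and $p=(3+\rho)/2$. There is $K=K(\rho)>1$ with the following property. For all non-negative $u,v$ there are weights $\lambda_C\ge0$ with $\Phi_{u,v}=\sum_C\lambda_CC$ and
\[
\sum_CK^{|C|}\lambda_C\,C(w)\le\|u\|_p\|v\|_p\qquad\text{for every }w .
\]
\end{theorem}
\begin{proof}
Note that $1+\rho<p<2$. We use induction on $n$, the case $n=0$ being trivial. Write $u=u_0(1+x_1r)$ and $v=v_0(1+y_1s)$. Here $u_0,r$ depend on $x'$, $v_0,s$ depend on $y'$, and $|r|,|s|\le1$. Then
\[
\Phi_{u,v}(w)=\Phi_{u_0,v_0}(w')+\rho w_1\Phi_{u_0r,\,v_0s}(w').
\]
We will write $1+\rho w_1rs$ as a non-negative combination of products of non-negative functions, and apply the inductive hypothesis to each product. A product that depends on $w_1$ is treated separately for the two values of $w_1$, multiplied by the corresponding indicator, and charged a factor $K$.

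We may assume $\|u_0\|_p=\|v_0\|_p=1$. From now on, expectations of functions of $x'$ are taken with density $u_0^p$, and those of functions of $y'$ with density $v_0^p$. Denote the associated norms by $[\,\cdot\,]_p$ and $[\,\cdot\,]_2$, so that $\|u_0\varphi\|_p=[\varphi]_p\le[\varphi]_2$. Put $q_u=\E r^2$, $q_v=\E s^2$ and $q=q_u+q_v$. The even binomial coefficients $\binom p{2i}$ are positive, so
\begin{equation}\label{eq:budget}
\|u\|_p^p=\E\,\frac{(1+r)^p+(1-r)^p}2\ge1+\frac p2(p-1)q_u ,
\end{equation}
and likewise for $v$. If $q=0$, the inductive hypothesis applies directly. Otherwise we compare $q$ with a constant $q_0=q_0(\rho)>0$ chosen below.

\medskip\noindent\emph{Case 1: $q\ge q_0$.} With $\zeta$ a uniform sign,
\[
1+\rho w_1rs=\E_\zeta(1+\zeta\sqrt\rho\,r)(1+\zeta\sqrt\rho\,w_1s).
\]
Since $p\le2$, Minkowski's inequality gives
\[
\bigl(\E_\zeta[1+\zeta\sqrt\rho\,r]_p^2\bigr)^{1/2}\le\bigl[\sqrt{1+\rho r^2}\,\bigr]_p\le\bigl(1+\tfrac p2\rho q_u\bigr)^{1/p}.
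\]
By Cauchy--Schwarz, the total charge is at most $K(1+\frac p2\rho q_u)^{1/p}(1+\frac p2\rho q_v)^{1/p}$. We have $\rho<p-1$ and $\max(q_u,q_v)\ge q_0/2$. By~\eqref{eq:budget}, the charge is at most $\|u\|_p\|v\|_p$ once $K-1$ is small in terms of $\rho$ and $q_0$.

\medskip\noindent\emph{Case 2: $0<q<q_0$.} Let $J=J(\rho)$ be a large integer. For $h>0$ put
\[
b(h)=h^{2-p}\bigl(\E|r|^p\one[|r|>h]+\E|s|^p\one[|s|>h]\bigr)\le q .
\]
Summing a geometric series gives $\sum_{j=1}^Jb(2^j\sqrt q)\le q/(1-2^{p-2})$. Fix $h=2^j\sqrt q$ with $1\le j\le J$ such that
\[
b:=b(h)\le\frac q{J(1-2^{p-2})}.
\]
We take $q_0$ small enough that $h\le1/4$. Put $\alpha=\max(h,|r|)$ and $\beta=\max(h,|s|)$. Then
\begin{equation}\label{eq:noisyid}
1+\rho w_1rs=\E_\zeta(1+\zeta\sqrt\rho\,\alpha)(1-\zeta\sqrt\rho\,\beta)+\rho\,\E_\zeta(\alpha+\zeta r)(\beta+\zeta w_1s),
\end{equation}
and all four factors are non-negative. Let $\hat r,\hat s$ be $r,s$ clipped to $[-h,h]$, so that $\alpha=h+|r-\hat r|$ and $\beta=h+|s-\hat s|$. The constants in $O(\cdot)$ below are absolute.

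Consider the first term of~\eqref{eq:noisyid}, which does not depend on $w_1$. We have $h\le\E\alpha\le2h$ and $\Var\alpha\le\E(r-\hat r)^2$, and likewise for $\beta$. Apply the inequality $[\varphi]_2\le\E\varphi+\Var\varphi/(2\E\varphi)$ to both factors, whose means are $1+O(h)$ and at least $1/2$. The charge is at most
\begin{equation}\label{eq:first}
1-\rho h^2+\frac\rho2\bigl(\E(r-\hat r)^2+\E(s-\hat s)^2\bigr)+O(hq).
\end{equation}

For the second term put $A_\zeta=[h+\zeta\hat r]_2$ and $B_\zeta=[h+\zeta w_1\hat s]_2$. Both lie in $[h/2,3h/2]$, because $\sqrt q\le h/2$. Splitting according to whether $|r|\le h$ gives
\[
[\alpha+\zeta r]_p^p\le A_\zeta^p+2^p\,\E|r|^p\one[|r|>h]\le A_\zeta^p+4h^{p-2}b .
\]
Thus $[\alpha+\zeta r]_p\le A_\zeta+O(b/h)$, and similarly $[\beta+\zeta w_1s]_p\le B_\zeta+O(b/h)$. Since $b\le h^2$ and $A_\zeta B_\zeta\le(A_\zeta^2+B_\zeta^2)/2$, the charge is at most
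\begin{equation}\label{eq:second}
K\rho\Bigl(h^2+\tfrac12\bigl(\E\hat r^2+\E\hat s^2\bigr)+O(b)\Bigr).
\end{equation}

We have $\hat r^2+(r-\hat r)^2\le r^2$, and likewise for $s$. For $K\le2$, the sum of~\eqref{eq:first} and~\eqref{eq:second} is therefore at most
\[
1+\frac\rho2\,q+q\cdot O\Bigl(\frac1{J(1-2^{p-2})}+2^J\sqrt{q_0}+4^J(K-1)\Bigr).
\]
By~\eqref{eq:budget}, $\|u\|_p\|v\|_p\ge1+\frac{p-1}2q-O(q_0q)$. As $p-1>\rho$, the required inequality holds if we choose $J$ large, then $q_0$ small, and finally $K>1$ close enough to $1$ for both cases. All three choices depend only on $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twoway}]
Take $\rho=1-\delta/L$, and let $\phi(w)$ be the expected output of the protocol in the noisy game on $w$. By~\eqref{eq:lip}, $|\phi(w)-f(w)|\le\sqrt\eps+\delta/2$.

For fixed coins, the protocol partitions the inputs into at most $2^c$ rectangles, each with an output in $[0,1]$. Apply Theorem~\ref{thm:noisyrect} to each rectangle, multiply by its output, sum, and average over the coins. This writes $\phi$ as a non-negative combination of conjunctions, in which those of width above $k$ contribute at most $2^cK^{-k}$ at every $w$. For $k=\lceil\log_K(2^{c+1}/\delta)\rceil$ this contribution is at most $\delta/2$, and we discard it. The same argument applies to $1-f$.
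\end{proof}

\end{document}
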